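\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathcal R}
\newcommand{\cc}{\mathfrak c}
\newcommand{\dd}{\mathsf d}
\newcommand{\ulim}[1]{#1\text{-}\!\lim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Multiple recurrence along one ultrafilter]{Multiple recurrence along one ultrafilter and its application}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that there is one ultrafilter $p$ on $\N$ such that any two commuting continuous self-maps $f,g$ of a compact metric space have a point $x$ with $\ulim p f^nx=\ulim p g^nx=x$. This answers a question from the 1990 problem list of Hart and van Mill. As an application, the multiple recurrence theorem for two maps holds in every product of metrizable systems. In contrast, we show that it fails on the Cantor cube of weight $\cc$.
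\end{abstract}

\subjclass[2020]{Primary 37B20; Secondary 54D80, 37A30}
\keywords{Multiple recurrence, idempotent ultrafilter, commuting maps}
\maketitle

\section{Introduction}
We write $\N$ for the positive integers and $\cc$ for the cardinality of the continuum. Compact spaces are nonempty and Hausdorff. A point $x$ is \emph{multiply recurrent} for maps $f,g$ if for every neighborhood $U$ of $x$ the set
\[R(x,U)=\{n\in\N: f^nx\in U,\ g^nx\in U\}\]
is nonempty. Our starting point is the following classical theorem.

\begin{thm}[\cite{FW78}]\label{thm:FW}
Any two commuting continuous self-maps of a compact metric space have a multiply recurrent point.
\end{thm}

Equivalently, there are a point $x$ and a non-principal ultrafilter $p$ on $\N$ with
\begin{equation}\label{eq:rec}
\ulim p f^nx=\ulim p g^nx=x.
\end{equation}
For a single map $f$ the ultrafilter can be fixed in advance: take any idempotent $p\in\beta\N$ and let $x=\ulim p f^nx_0$. Li developed this link between algebra and recurrence into a general correspondence. Let $\mathcal F$ be a proper, upward closed, partition regular family of subsets of $\N$, and let $h(\mathcal F)$ be the set of ultrafilters contained in $\mathcal F$.

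\begin{thm}[\cite{L12}]\label{thm:Li}
Suppose that $h(\mathcal F)$ is a subsemigroup of $\beta\N$. Then all return time sets of a point $x$ under a continuous map $f$ belong to $\mathcal F$ if and only if $\ulim p f^nx=x$ for some idempotent $p\in h(\mathcal F)$.
\end{thm}

For two maps an idempotent provides a recurrent point of each, but the two points need not coincide. The next question appears in \cite{HM90} and again in its update \cite{HM22}.

\begin{que}\label{que}
Is there a non-principal ultrafilter $p$ on $\N$ such that every pair of commuting continuous self-maps of the Cantor set has a point satisfying \eqref{eq:rec}?
\end{que}

The question belongs to the study of Theorem \ref{thm:FW} in non-metrizable spaces, for which see Balcar, Kal\'a\v sek and Williams \cite{BKW87}. There are $\cc$ pairs of maps to handle. Under Martin's axiom one can deal with them one at a time by Baire category, so the difficulty is to avoid additional axioms. We give a positive answer in ZFC.

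\begin{thm}\label{thm:main}
There is an idempotent $p\in\beta\N$, all of whose members have positive upper density, such that any two commuting continuous self-maps $f,g$ of a compact metric space have a point satisfying \eqref{eq:rec}. If $f,g$ are homeomorphisms preserving a Borel probability measure $\mu$, then every Borel set of positive $\mu$-measure contains such a point.
\end{thm}

Since $p$-limits are computed coordinatewise, we obtain

\begin{cor}\label{cor:prod}
Let $f_i,g_i$ be commuting continuous self-maps of compact metric spaces $X_i$, where $i$ runs over an arbitrary set. Then $\prod f_i$ and $\prod g_i$ have a multiply recurrent point $x$, and each $R(x,U)$ has positive upper density.
\end{cor}

A positive answer to Question \ref{que} would also follow if Theorem \ref{thm:FW} held on the Cantor cube $\{0,1\}^{\cc}$. It does not.

\begin{thm}\label{thm:cube}
There is a continuous self-map $T$ of $\{0,1\}^{\cc}$ such that $T$ and $T^2$ have no multiply recurrent point.
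\end{thm}

The proof of Theorem \ref{thm:main} iterates the idea behind Theorem \ref{thm:Li}: the ultrafilters in $h(\mathcal F)$ that fix given points form a closed subsemigroup. We take for $\mathcal F$ the sets of positive measure for an invariant mean, and shrink the semigroup $\cc$ times. At each step the indicator of $R(x,U)$ splits into a structured part and a remainder. The remainders of different points are orthogonal, so fewer than $\cc$ earlier choices cannot interfere with all of them. The structured part is controlled by keeping a form of the Lebesgue density theorem true along the semigroup. Addition of ultrafilters is what allows us to maintain this property.

Section 2 fixes notation and lists the results we quote. Section 3 proves a pointwise ergodic theorem, and Section 4 uses it to split the return time sets. Section 5 treats semigroups with the density property. Theorem \ref{thm:main} is proved in Section 6 and Theorem \ref{thm:cube} in Section 7.

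\section{Means, ultrafilters and nilsequences}
Addition in $\beta\Z$ is given by
\[\ulim{(p+q)}\phi=\ulim p_k\ \ulim q_n\phi(k+n),\qquad \phi\in\ell^\infty(\Z).\]
Every nonempty closed subsemigroup contains an idempotent. Every member of an idempotent of $\beta\N$ is an IP set, that is, it contains all finite sums of some sequence \cite{HS98}.

A \emph{mean} is a positive functional $m$ on $\ell^\infty(\Z)$ with $m(1)=1$. We also view it as a measure on $\beta\Z$, and view ultrafilters as means. Its support consists of the ultrafilters all of whose members have positive measure.

Fix a weak$^*$ cluster point $\dd$ of the means $\phi\mapsto\frac1N\sum_{n=1}^N\phi(n)$. It is shift invariant, so $\supp\dd$ is a closed left ideal of $\beta\Z$ contained in $\beta\N\setminus\N$. Bounded sequences define elements of $L^\infty(\dd)\subset L^2(\dd)$. For $\R\subset\ell^\infty(\Z)$ put
\[Z(\R)=\{p\in\supp\dd: \ulim p\phi=\phi(0)\text{ for all }\phi\in\R\}.\]

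\begin{lem}\label{lem:semi}
If $\R$ is invariant under all shifts, then $Z(\R)$ is closed and $Z(\R)+Z(\R)\subset Z(\R)$.
\end{lem}
\begin{proof}
Closedness is clear. For $p,q\in Z(\R)$ and $\phi\in\R$ we have $\ulim q_n\phi(k+n)=\phi(k)$ for all $k$, so $\ulim{(p+q)}\phi=\phi(0)$.
\end{proof}

A \emph{measure preserving system} $(W,\nu,S)$ is a standard probability space with an invertible measure preserving map. For a function $e$ on $W$ put $Se=e\circ S$ and $e_w=(e(S^nw))_{n\in\Z}$. Let $\Lambda$ be a subgroup of the unit circle. The projection $P_\Lambda$ onto the closed span of the eigenfunctions with eigenvalue in $\Lambda$ is a conditional expectation. A \emph{$\Lambda$-function} is a bounded Borel function $e$ on some measure preserving system with $P_\Lambda e=e$. For $|\theta|=1$ let $\chi_\theta=(\theta^n)_{n\in\Z}$.

\begin{lem}\label{lem:eig}
Let $e$ be a $\Lambda$-function and $\Lambda_0\le\Lambda$. Let $\Pi$ be a bounded operator on $L^2(\dd)$ which fixes $\chi_\theta$ for $\theta\in\Lambda_0$ and annihilates $\chi_\theta$ for $\theta\in\Lambda\setminus\Lambda_0$. Then $\Pi e_w=(P_{\Lambda_0}e)_w$ for a.e.\ $w$.
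\end{lem}
\begin{proof}
This is clear for finite sums of bounded eigenfunctions. By Birkhoff's theorem, $\int\|u_w\|_{L^2(\dd)}^2\,d\nu=\|u\|_2^2$ for every bounded $u$. Hence we may approximate $e$ in $L^2(\nu)$ by such sums and pass to a subsequence.
\end{proof}

A \emph{basic nilsequence} is a sequence $\psi(T^n\omega_0)$, where $(\Omega,T)$ is a $2$-step nilsystem, $\omega_0\in\Omega$ and $\psi\in C(\Omega)$. A \emph{nilsequence} is a uniform limit of basic ones; only two steps are used in this paper. Nilsequences form an algebra and have Ces\`aro limits. An orbit closure in a countable product of nilsystems is minimal, distal and uniquely ergodic. We shall use the following five results.

\begin{thm}[\cite{Fr15}]\label{thm:Fr}
Let $f,g$ be commuting invertible measure preserving maps of a probability space and let $F,G,H$ be bounded. Then $n\mapsto\int H\cdot f^nF\cdot g^nG$ lies in the $L^2(\dd)$-closure of the nilsequences.
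\end{thm}

\begin{thm}[\cite{HK05,HK09}, {\cite[Proposition 3.1]{CFH11}}]\label{thm:HK}
Let $\Psi$ be a bounded function on a measure preserving system, not necessarily ergodic, and let $\varepsilon>0$. Then $\Psi=\Psi_1+\Psi_2+\Psi_3$ with bounded summands, where $\|\Psi_3\|_1<\varepsilon$ and, for a.e.\ $w$,
\begin{enumerate}
\item $(\Psi_1(S^nw))_{n\in\N}$ is a nilsequence;
\item $\frac1N\sum_{n=1}^N\Psi_2(S^nw)u(n)\to0$ for every nilsequence $u$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Fu63,G75}]\label{thm:RIM}
A factor map between minimal distal metric systems carries a continuous equivariant family of probability measures on its fibers.
\end{thm}

\begin{thm}[\cite{FK85,FK91}]\label{thm:FK}
Let $f,g$ be commuting measure preserving maps and $\mu(U)>0$. There is $c>0$ such that every IP set contains an $n$ with $\mu(U\cap f^{-n}U\cap g^{-n}U)\ge c$.
\end{thm}

This uniform version follows from the density Hales--Jewett theorem. Given $n_1,\dots,n_r$, apply it to the set of words $w\in\{0,1,2\}^r$ with $f^{\sum_{w_i=1}n_i}g^{\sum_{w_i=2}n_i}x\in U$. For $r$ large in terms of $\mu(U)$ one gets $c=4^{-r}\mu(U)/2$.

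\begin{thm}[\cite{M67}]\label{thm:My}
Let $(X,\mu)$ be a non-atomic standard probability space and let $E\subset X^2$ be conull. There is $P\subset X$ of cardinality $\cc$ with $(x,x')\in E$ for all distinct $x,x'\in P$.
\end{thm}

\section{Pointwise convergence of double averages}
The aim of this section is the following theorem.

\begin{thm}\label{thm:pet}
Let $f,g$ be commuting invertible measure preserving maps of a probability space $(X,\mu)$ and $F,G\in L^\infty(\mu)$. Then $\frac1N\sum_{n=1}^NF(f^nx)G(g^nx)$ converges for a.e.\ $x$.
\end{thm}

For powers of one map this is due to Bourgain \cite{B90}; for norm-variation estimates in the commuting case see \cite{DKST19}. The method below is not ours. We recall the idea of running the heat flow on traces of $3/2$ powers of Gram matrices from recent preprints of OpenAI on the triangular Hilbert transform. We claim no priority for Theorem \ref{thm:pet}, and prove it in full because we have no published reference.

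Put $\gamma_s(t)=(2\pi s)^{-1/2}e^{-t^2/2s}$ and $\psi_{k,s}=s^{k/2}\gamma_s^{(k)}$. Constants implied by $\lesssim$ depend only on $k$. The theorem will be deduced from a finite inequality.

\begin{prop}\label{prop:osc}
Let $k\ge3$, $J\ge1$, $4\le s_0<\dots<s_M$, and let $I\subset\Z$ be finite. Let $A_1,\dots,A_M,B,C$ be $I\times I$ matrices with entries in $[-1,1]$ such that $\sum_{i<M}|A_{i+1}(a,b)-A_i(a,b)|\le J$ for all $a,b$. Then
\[\sum_{i=1}^M\int_{s_{i-1}}^{s_i}\Big|\sum_{a,b,c}A_i(a,b)B(b,c)C(c,a)\psi_{k,s}(a+b+c)\Big|\frac{ds}s\lesssim\sqrt J\,|I|^2.\]
\end{prop}

We begin with some linear algebra. Let $\Sigma$ be a positive semidefinite real matrix with nonzero eigenvalues $\sigma_i^2$, and let $V$ be symmetric with range contained in that of $\Sigma$. The second derivative of $\tr(\Sigma+tV)^{3/2}$ at $t=0$, computed in an eigenbasis, is
\[Q_\Sigma(V)=\frac32\sum_{i,j}\frac{V_{ij}^2}{\sigma_i+\sigma_j}
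=\frac3\pi\int_0^\infty\lambda^2\tr\big(((\Sigma+\lambda^2)^{-1}V)^2\big)\,d\lambda.\]
Inversion reverses the order of positive matrices, and $\tr(AVAV)\le\tr(BVBV)$ for $0\le A\le B$. Together with homogeneity this gives
\begin{equation}\label{eq:mono}
\Sigma\le c\,\Sigma'\quad\Longrightarrow\quad Q_{\Sigma'}(V)\le c^{1/2}Q_\Sigma(V).
\end{equation}
In the rest of this section the indices $u,v$ are taken modulo $3$.

\begin{lem}\label{lem:trace}
Let $K_{uv}=K_{vu}^T$ $(u\ne v)$ be real square matrices, let $h_v$ be symmetric, and let $K_v$ be the block row $[K_{v,v+1}\ K_{v,v-1}]$. Then
\[|\tr(h_0K_{01}h_1K_{12}h_2K_{20})|\le\frac\pi3\max_v\|h_v\|\sum_vQ_{K_v^TK_v}(K_v^Th_vK_v).\]
\end{lem}
\begin{proof}
For $\lambda>0$ put $\Pi_v=K_v(K_v^TK_v+\lambda^2)^{-1}K_v^T$, and let $n_v(\lambda)$ be the Hilbert--Schmidt norm of $\Pi_v^{1/2}h_v\Pi_v^{1/2}$. The $v$th term of the sum on the right is $\frac3\pi\int_0^\infty\lambda^2n_v^2\,d\lambda$.

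Let $K=K_{uv}$. Define $K^\lambda$ by replacing each singular value $\sigma$ of $K$ by $\sigma\lambda^2/(\sigma^2+\lambda^2)$. As $\lambda$ goes from $0$ to $\infty$, $K^\lambda$ goes from $0$ to $K$. Put
\[P=KK^T(KK^T+\lambda^2)^{-1},\qquad P'=K^TK(K^TK+\lambda^2)^{-1}.\]
Comparing singular values, we find contractions $O,O'$ with
\[K^\lambda=\lambda P^{1/2}O=\lambda OP'^{1/2},\qquad \partial_\lambda K^\lambda=P^{1/2}O'P'^{1/2}.\]
Since $KK^T\le K_uK_u^T$, we have $P\le\Pi_u$, so $P^{1/2}$ is $\Pi_u^{1/2}$ times a contraction. Likewise $P'^{1/2}$ is a contraction times $\Pi_v^{1/2}$. Thus, for some contractions $O_i$,
\[\partial_\lambda K_{01}^\lambda=\Pi_0^{1/2}O_1\Pi_1^{1/2},\quad K_{12}^\lambda=\lambda\Pi_1^{1/2}O_2,\quad K_{20}^\lambda=\lambda O_3\Pi_0^{1/2}.\]
It follows that
\[|\tr(h_0(\partial_\lambda K_{01}^\lambda)h_1K_{12}^\lambda h_2K_{20}^\lambda)|\le\lambda^2\|h_2\|n_0n_1.\]
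The other two terms of $\partial_\lambda\tr(h_0K_{01}^\lambda h_1K_{12}^\lambda h_2K_{20}^\lambda)$ satisfy the cyclic bounds. Add the three and integrate in $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:osc}]
For a real matrix $R$ and positive diagonal matrices $\alpha,\beta$, define
\[E(R;\alpha,\beta)=\tr(\beta^{1/2}R^T\alpha R\beta^{1/2})^{3/2}=\tr(\alpha^{1/2}R\beta R^T\alpha^{1/2})^{3/2}.\]
The rank does not depend on $\alpha,\beta$, so $E$ is smooth in $(\alpha,\beta)$. It is convex in $\alpha$ and convex in $\beta$, with Hessians given by $Q$.

Put $\kappa=\sqrt J$. For the moment fix $i$, and let $R_{01}=A_i$, $R_{12}=\kappa B$, $R_{20}=\kappa C$ and $R_{vu}=R_{uv}^T$. For $s\ge1$ and $z\in\mathbb R^3$ let $w_v$ and $W_v$ be the diagonal matrices with entries $\gamma_s(a-z_v)$ and $\gamma_{2s}(a-z_v)$, $a\in I$. Their traces are at most $2$. A prime on them denotes $\partial_v=\partial/\partial z_v$. Define
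\[E_v=E([R_{v,v+1}\ R_{v,v-1}];w_v,W_{v+1}\oplus W_{v-1}),\qquad E_{vu}=E(R_{vu};w_v,W_u),\]
\[[\Theta]=\int_{\mathbb R^3}\Theta(z)\gamma_{2s}(z_0+z_1+z_2)\,dz,\qquad
\mathcal E(s)=\sum_v[E_v]+\sum_{u\ne v}[E_{vu}].\]
Let $D_v\ge0$ be the Hessian of $E_v$ in its row weight, in the direction $w_v'$.

{\bf Claim}: $\mathcal E'(s)\le-\frac12\sum_v[D_v]$.

{\bf Proof of the Claim}: Fix $v$ and abbreviate $v\pm1$ to $\pm$. Let $H_{++},H_{+-},H_{--}$ be the entries of the Hessian of $E_v$ in its column weight, in the directions $W_+'\oplus0$ and $0\oplus W_-'$. Since $\partial_sw_v=\frac12w_v''$ and $\partial_sW_u=W_u''$, the chain rule gives
\[\partial_sE_v=\tfrac12(\partial_v^2E_v-D_v)+(\partial_+^2E_v-H_{++})+(\partial_-^2E_v-H_{--}).\]
Integration by parts shows that $[\partial_v^2E_v]$, $[\partial_\pm^2E_v]$ and $[\partial_+\partial_-E_v]=[H_{+-}]$ all equal $\int E_v\gamma_{2s}''(z_0+z_1+z_2)\,dz$. This is also the term obtained by differentiating $\gamma_{2s}$ in $s$. These operations are justified because $E_v\gamma_{2s}(z_0+z_1+z_2)$ has Gaussian decay in $z$, and each derivative used is at most $E_v$ times a polynomial in $|z|$, locally uniformly in $s$.

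By convexity $2H_{+-}\le H_{++}+H_{--}$. Therefore
\[\frac d{ds}[E_v]=\tfrac72[H_{+-}]-\tfrac12[D_v]-[H_{++}+H_{--}]\le-\tfrac12[D_v]+\tfrac34[H_{++}+H_{--}].\]
The function $E_{vu}$ does not depend on the third coordinate, so its integral against $\gamma_{2s}''$ vanishes. The same computation then gives $\frac d{ds}[E_{vu}]\le-[H_u]$, where $H_u$ is the Hessian of $E_{vu}$ in the direction $W_u'$. Finally, put
\[\Sigma_u=w_v^{1/2}R_{vu}W_uR_{uv}w_v^{1/2}.\]
By \eqref{eq:mono}, $H_{uu}=Q_{\Sigma_++\Sigma_-}(\partial_u\Sigma_u)\le Q_{\Sigma_u}(\partial_u\Sigma_u)=H_u$. Summing proves the Claim.

Next let $\tau=\tr(w_0'R_{01}w_1'R_{12}w_2'R_{20})$. Apply Lemma \ref{lem:trace} with
\[K_{uv}=W_u^{1/2}R_{uv}W_v^{1/2},\qquad h_v=w_v'W_v^{-1},\]
noting that $\|h_v\|\lesssim s^{-1/2}$. The $v$th term there is the Hessian $D_v$ with the base point $w_v$ replaced by $W_v$ and the direction unchanged. As $w_v\le\sqrt2\,W_v$, \eqref{eq:mono} yields
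\[|\tau|\lesssim s^{-1/2}\sum_vD_v.\]
Let $L(s)$ be the sum over $a,b,c$ in the proposition. Convolving four Gaussians gives
\[\kappa^2L(4s)=\pm(4s)^{k/2}\int_{\mathbb R^3}\tau\,\gamma_s^{(k-3)}(z_0+z_1+z_2)\,dz.\]
Since $|\gamma_s^{(k-3)}|\lesssim s^{-(k-3)/2}\gamma_{2s}$, the Claim implies
\begin{equation}\label{eq:diss}
\kappa^2|L(4s)|/s\lesssim-\mathcal E'(s).
\end{equation}

It remains to bound $\mathcal E$ and its changes with $i$. Write $K=\alpha^{1/2}R\beta^{1/2}$ for any of our weighted matrices. Then $E\le\|K\|_{HS}^3\lesssim\kappa\|K\|_{HS}^2$ and $[\alpha_a\beta_b]=1$, so $0\le\mathcal E\lesssim\kappa^3|I|^2$.

The gradient of $E$ in $K$ is $3(KK^T)^{1/2}K$. By the Cauchy--Schwarz inequality, its $(a,b)$ entry is at most three times the product of the norms of row $a$ and column $b$ of $K$. Suppose that this entry comes from $R_{01}$ or $R_{10}$. Then its column in $R$ has entries bounded by $1$ and its row has entries bounded by $\kappa$, whence $|\partial E/\partial R(a,b)|\lesssim\kappa\alpha_a\beta_b$. Moving linearly from $A_i$ to $A_{i+1}$ therefore changes $\mathcal E$ by $O(\kappa\sum_{a,b}|A_{i+1}(a,b)-A_i(a,b)|)$.

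Integrate \eqref{eq:diss} over $[s_{i-1}/4,s_i/4]$ and sum over $i$. The left side of the proposition is then $\lesssim\kappa^{-2}(\kappa^3+\kappa J)|I|^2=2\sqrt J|I|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pet}]
We may assume that $F,G$ take values in $[-1,1]$. Put
\[M_k(s,x)=\sum_{n\in\Z}\psi_{k,s}(n)F(f^nx)G(g^nx),\]
which is bounded for $s\ge1$. Let $k\ge3$, and let $H_1,\dots,H_M:X\to[-1,1]$ be measurable with $\sum_i|H_{i+1}-H_i|\le J$. Apply Proposition \ref{prop:osc} with $I=\{-N,\dots,N\}$ and
\[A_i(a,b)=H_i(f^{-a}g^{-b}x),\quad B(b,c)=F(f^{b+c}g^{-b}x),\quad C(c,a)=G(f^{-a}g^{a+c}x).\]
The number of solutions of $a+b+c=n$ in $I^3$, divided by $|I|^2$, is at most $1$ and tends to $3/4$. Integrating in $x$ and letting $N\to\infty$, we get
\begin{equation}\label{eq:osc}
\Big|\int_X\sum_iH_i(x)\int_{s_{i-1}}^{s_i}M_k(s,x)\frac{ds}s\,d\mu\Big|\lesssim\sqrt J.
\end{equation}

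Suppose that $\int_4^\infty M_k(s,x)\,ds/s$ diverges on a set of positive measure. Then for some $\varepsilon>0$, on a set of measure greater than $\varepsilon$, the integral has modulus greater than $\varepsilon$ over infinitely many disjoint intervals with rational endpoints. Given $j$, a finite set of endpoints $s_0<\dots<s_M$ supplies $j$ such intervals for all $x$ in a set of measure greater than $\varepsilon$. Select these measurably. Let $H_i(x)$ be the sign of the integral over the selected interval containing $[s_{i-1},s_i]$, and $0$ if there is none. Then \eqref{eq:osc} gives $\varepsilon^2j\lesssim\sqrt{2j}$, which is false for large $j$.

So for a.e.\ $x$ these integrals converge for all $k\ge3$. Fix such an $x$. The heat equation gives
\[s\partial_sM_k=\tfrac k2M_k+\tfrac12M_{k+2},\]
so $M_k(s)$ converges as $s\to\infty$ for $k\ge3$. For $k=1,2$ it converges because
\[M_k(s)=-\tfrac12s^{k/2}\int_s^\infty t^{-k/2-1}M_{k+2}(t)\,dt.\]
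For $k=0$ use $s\partial_s(M_0-\frac12M_2)=-\frac14M_4$.

Hence $\frac1N\sum_n\psi(n/N)F(f^nx)G(g^nx)$ converges whenever $\psi$ is a polynomial times $\gamma_1$. Such $\psi$ are dense in $L^1(\mathbb R)$, and $\frac1N\sum_n|\psi-1_{(0,1]}|(n/N)\to\|\psi-1_{(0,1]}\|_1$. The theorem follows.
\end{proof}

\section{The structured part of a return time set}
In this section $f,g$ are commuting homeomorphisms of a compact metric space $X$ preserving a Borel probability measure $\mu$. For bounded real Borel functions $F,G,H$ put
\[\Phi_{F,G}(x)=(F(f^nx)G(g^nx))_{n\in\Z},\qquad c_{H,F,G}(n)=\int H\cdot f^nF\cdot g^nG\,d\mu.\]
We omit $F,G$ from the notation when they are fixed. Let $\Gamma$ be the countable group generated by the eigenvalues of $f$ and $g$, and write $P^f,P^g$ for their projections $P_\Gamma$.

By Theorem \ref{thm:Fr} and separability, there are countably many basic nilsequences whose closed span in $L^2(\dd)$ contains all $c_{H,F,G}$ and all $\chi_\theta$, $\theta\in\Gamma$. Let $(Y,T)$ be the orbit closure of the base point $y_0$ in the product of the corresponding nilsystems. Identify $u\in C(Y)$ with the nilsequence $u(T^ny_0)$. By unique ergodicity this embeds $L^2(Y)$ in $L^2(\dd)$, and the projection $\E_Y$ onto it is a conditional expectation. Define
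\[\Phi^\sharp(x)=\E_Y\Phi(x),\qquad r(x)=\Phi(x)-\Phi^\sharp(x).\]

\begin{lem}\label{lem:orth}
\begin{enumerate}
\item The map $\Phi^\sharp:X\to L^2(Y)$ is $\mu$-measurable, and $\int H\Phi^\sharp\,d\mu=c_H$ for all $H$.
\item $r(x)\perp r(x')$ for $\mu\times\mu$-a.e.\ $(x,x')$.
\item $\Phi_{F,1}^\sharp=\Phi_{P^fF,1}$ and $\Phi^\sharp_{1,G}=\Phi_{1,P^gG}$ almost everywhere.
\end{enumerate}
\end{lem}
\begin{proof}
By Theorem \ref{thm:pet} on $X\times X$, the inner product $K(x,x')=\langle\Phi(x),\Phi(x')\rangle$ is a.e.\ an ordinary Ces\`aro limit. So $K$ is measurable, and dominated convergence gives
\[\langle\Phi(x),c_{H'}\rangle=\int K(x,x')H'(x')\,d\mu(x')\quad\text{a.e.},\]
\[\langle c_H,c_{H'}\rangle=\iint K(x,x')H(x)H'(x')\,d\mu\,d\mu.\]
Let $\Phi^0(x)$ be the projection of $\Phi(x)$ onto the closed span of the $c_H$, a subspace of $L^2(Y)$. The two formulas show that $\Phi^0$ is measurable and $\int H\Phi^0\,d\mu=c_H$. Hence $\langle\Phi^0(x),\Phi^0(x')\rangle=K(x,x')$ a.e. In other words, $r^0=\Phi-\Phi^0$ has orthogonal values at a.e.\ pair.

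Let $u\in L^2(\dd)$ and $\varepsilon>0$. If $\{x:|\langle r^0(x),u\rangle|>\varepsilon\}$ were not null, Fubini's theorem would let us choose in it successively $x_1,x_2,\dots$ with the $r^0(x_i)$ pairwise orthogonal. This contradicts Bessel's inequality. Letting $u$ run over a countable dense subset of $L^2(Y)$, we obtain $\Phi^\sharp=\Phi^0$ a.e. This proves (1) and (2).

For (3), take $G=1$. If $P^fF=0$, then every $c_H$ vanishes in $L^2(\dd)$ by Wiener's lemma, so $\Phi^\sharp=0$ by (1). If $P^fF=F$, use Lemma \ref{lem:eig}. The case of $g$ is symmetric.
\end{proof}

We need to approximate $\Phi^\sharp(x)$ by continuous functions, with an error that involves only one map at a time. The passage from dual functions to joinings used below is familiar from proofs of norm convergence; see \cite{A10}.

\begin{prop}\label{prop:tame}
For every $\varepsilon>0$ there are a bounded Borel function $e\ge0$ with $\int e\,d\mu<\varepsilon$ and a bounded measurable map $N:X\to C(Y)$ such that, for a.e.\ $x$,
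\[|\Phi_{F,G}^\sharp(x)-N(x)|\le\Phi^\sharp_{e,1}(x)+\Phi^\sharp_{1,e}(x)\quad\text{in }L^\infty(\dd).\]
\end{prop}
\begin{proof}
Call $(F,G)$ \emph{tame} if the conclusion holds for all $\varepsilon$. For fixed $G$, the bounded $F$ with $(F,G)$ tame form a vector space. It contains every bounded function in its $L^1$-closure, because $\E_Y$ is positive and
\[|\Phi_{F,G}-\Phi_{F',G}|\le\|G\|_\infty\Phi_{|F-F'|,1}.\]
The same holds with the roles of $F$ and $G$ reversed.

An \emph{$f$-dual function} is a weak limit of the form
\[D=\dd_j\big(u(j)\cdot f^{-j}H\cdot(f^{-1}g)^jG'\big),\]
where $u$ is a real basic nilsequence, $H,G'$ are bounded and real, and $\dd_j$ is the mean in the variable $j$. Thus $\int FD\,d\mu=\langle c_{H,F,G'},u\rangle$. If $F$ is orthogonal to all $f$-dual functions, then $\Phi^\sharp_{F,G}=0$ by Theorem \ref{thm:Fr} and Lemma \ref{lem:orth}(1). So we may replace $F$ by its conditional expectation on the $\sigma$-algebra they generate. Define $g$-dual functions symmetrically and treat $G$ in the same way. By the first paragraph, we may assume that $F$ is a product of $k$ $f$-dual functions and $G$ is a product of $l$ $g$-dual functions.

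Let $(\mu_x)$ be the ergodic decomposition of $\mu$ under $f^{-1}g$, so that $f_*\mu_x=g_*\mu_x=\mu_{fx}$. Consider $D$ as above, with $u(j)=\psi(T^j\omega_0)$. Take the $\dd$-average in $j$ of the laws of
\[(x,\ T^j\omega_0,\ f^{-j}x,\ (f^{-1}g)^jx)\]
and disintegrate it over the first coordinate into measures $\lambda^D_x$. All three marginals on $X$ equal $\mu$, so the average also computes integrals of products of bounded Borel functions of these coordinates with a continuous function of $\omega$. Replacing $j$ by $j+n$ in the definition of $D$, we obtain
\[D(f^nx)=\int\psi(T^n\omega)H(z)G'(g^ny)\,d\lambda^D_x(\omega,z,y)\quad\text{a.e.}\]
By the mean ergodic theorem, $y$ has law $\mu_x$ under $\lambda^D_x$.

Multiply these formulas and their analogues for $g$-dual functions, and let $\lambda_x$ be the product of the corresponding measures. We get
\begin{equation}\label{eq:rep}
\Phi(x)(n)=\int\xi_\zeta(n)\Psi(S^nw(\zeta))\,d\lambda_x(\zeta).
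\end{equation}
Here $\xi_\zeta$ is a nilsequence, Borel in $\zeta$ and bounded by a constant $C\ge1$. The point $w(\zeta)\in X^{k+l}$ has law $\nu_x=\mu_x^{\otimes(k+l)}$, the function $\Psi$ is bounded, and $S$ acts by $g$ on the first $k$ coordinates and by $f$ on the others. Since $S_*\nu_x=\nu_{fx}$, the measure $\nu=\int\nu_x\,d\mu$ is $S$-invariant.

Apply Theorem \ref{thm:HK} to $\Psi$ with $\varepsilon/C$, and split \eqref{eq:rep} into three terms. The term with $\Psi_3$ is bounded by $e(f^nx)$, where $e(x)=C\int|\Psi_3|\,d\nu_x$. In the other two terms, inner products with $u\in C(Y)$ may be taken under the integral sign, because the Ces\`aro limits exist. So the term with $\Psi_2$ is annihilated by $\E_Y$, and the term with $\Psi_1$ is sent to
\[N(x)=\int\E_Y\eta_\zeta\,d\lambda_x(\zeta),\qquad\eta_\zeta(n)=\xi_\zeta(n)\Psi_1(S^nw(\zeta)).\]

It remains to see that this integral can be taken in $C(Y)$. A nilsequence $\eta$ is a continuous function on an extension $Y'\to Y$ of the same kind as $Y$. The fiber measures of Theorem \ref{thm:RIM} integrate to an invariant measure on $Y'$, hence to the unique one. Therefore $\E_Y\eta\in C(Y)$, with norm at most $\|\eta\|_\infty$. Inner products with a countable dense set separate the points of the separable Banach space $C(Y)$, so they generate its Borel $\sigma$-algebra. Thus $\zeta\mapsto\E_Y\eta_\zeta$ is a bounded measurable map into $C(Y)$, and so is $N$.
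\end{proof}

\section{Semigroups with the density property}
Let $\B$ be a sub-$\sigma$-algebra of the measure space $(\beta\Z,\dd)$, taken modulo null sets. Put
\[\Lambda(\B)=\{\theta:\chi_\theta\text{ is $\B$-measurable}\}.\]
We call $\B$ \emph{saturated} if $\E(\chi_\theta|\B)=0$ for every $\theta\notin\Lambda(\B)$. A pair $(\B,\R)$ is \emph{good} if
\begin{enumerate}
\item $\B$ is saturated;
\item $\R$ is a shift invariant set of bounded $\B$-measurable sequences, and $Z(\R)\ne\emptyset$;
\item for every $\Lambda(\B)$-function $e$ we have $e_w\in\R$ for a.e.\ $w$.
\end{enumerate}
Pairs are ordered by inclusion in both entries. Condition (3) says that almost every $w$ is a point of continuity of $e$ along the semigroup $Z(\R)$. It is an analogue of the invariant densities of A. and C. Ionescu Tulcea \cite{IT67}, and our use of martingales at limit stages follows lifting theory.

Let $T$ stand for an operator defined on every measure preserving system, such as $P_{\Lambda_0}$. A mean $m$ \emph{represents $T$ on $\Lambda$} if, for each $\Lambda$-function $e$,
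\[m(e_w)=Te(w)\quad\text{for a.e. }w.\]

Suppose that $\B$ is saturated and that $q\in\supp\dd$ represents the identity on $\Lambda(\B)$. Let $\R(\B,q)$ consist of the bounded sequences $\phi$ such that all shifts of $\phi$ are $\B$-measurable and $\ulim q_n\phi(k+n)=\phi(k)$ for all $k$. By Lemma \ref{lem:eig}, the pair $(\B,\R(\B,q))$ is good.

Conversely, let $(\B,\R)$ be good and $p\in Z(\R)$. Since $p\in\supp\dd$, the functional $\ulim p$ extends to a positive functional $\tilde p$ on $L^\infty(\dd)$. Fix an extension and define the mean
\[m_p(\phi)=\tilde p(\E(\phi|\B)).\]
It vanishes on $\dd$-null sets and on $|\phi-\phi(0)|$ for $\phi\in\R$, so $\supp m_p\subset Z(\R)$. By Lemma \ref{lem:eig} and condition (3), $m_p$ represents $P_{\Lambda(\B)}$ on the whole circle group.

The next two propositions are the limit step and the successor step of our recursion.

\begin{prop}\label{prop:limit}
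Let $(\B_\beta,\R_\beta)_{\beta<\alpha}$ be an increasing chain of good pairs, where $\alpha$ is a limit ordinal. Then it has a good upper bound $(\B,\R)$ with $\B=\bigvee_\beta\B_\beta$.
\end{prop}
\begin{proof}
A character orthogonal to all $L^2(\B_\beta)$ is orthogonal to $L^2(\B)$. So $\B$ is saturated and $\Lambda(\B)=\bigcup_\beta\Lambda(\B_\beta)$. If $\alpha$ has uncountable cofinality, each $\Lambda(\B)$-function is a $\Lambda(\B_\beta)$-function for some $\beta$. By compactness we may then take $\R=\bigcup_\beta\R_\beta$.

Otherwise choose $\beta_j\uparrow\alpha$ and $p_j\in Z(\R_{\beta_j})$. Let $m$ be a cluster point of the means $m_{p_j}$, formed with respect to $\B_{\beta_j}$. By martingale convergence, $m$ represents the identity on $\Lambda(\B)$. Applying this to $e$ and $|e|^2$ gives $m(|e_w-e(w)|^2)=0$ a.e. So any $q\in\supp m$ represents the identity too. As $q\in Z(\R_\beta)$ for all $\beta$, we take $\R=\R(\B,q)$.
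\end{proof}

\begin{prop}\label{prop:ext}
Let $(\B,\R)$ be good, $p\in Z(\R)$, and let $\mathcal C\subset L^\infty(\dd)$ be countable. Let $\mathcal S\subset\ell^\infty(\Z)$ be countable and shift invariant, with $Z(\mathcal S)\cap\supp m_p\ne\emptyset$. Then there is a good pair $(\B',\R')$ such that $\B'$ is countably generated over $\B$, $\mathcal C\subset L^\infty(\B')$ and $\R'\supset\R\cup\mathcal S$.
\end{prop}

We first prove a differentiation lemma in the spirit of Edwards and Hewitt \cite{EH65}, using the classical $TT^*$ argument. For $q\in\beta\Z$ put $t_q(\theta)=\ulim q\theta^n$, which is a character of the discrete circle group. On the range of $P_\Lambda$ the strong limit $S^q=\ulim q S^n$ exists, and it multiplies $\theta$-eigenfunctions by $t_q(\theta)$. It is unitary and multiplicative on bounded functions, and both it and its inverse preserve positivity.

\begin{lem}\label{lem:diff}
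Let $\Lambda_0\le\Lambda$ have countable index, and let $m$ represent $P_{\Lambda_0}$ on $\Lambda$. Let $q\in\supp m$ and $A_1,A_2,\dots\in q$. Then some $q'\in\supp m$ contains every $A_j$ and represents $S^q$ on $\Lambda$.
\end{lem}
\begin{proof}
The hypothesis, applied to rotations, gives $m(\chi_\theta)=1_{\Lambda_0}(\theta)$ for $\theta\in\Lambda$. So $\chi_\theta=1$ on $\supp m$ for $\theta\in\Lambda_0$, and characters from distinct cosets of $\Lambda_0$ in $\Lambda$ are orthonormal in $L^2(m)$.

We choose decreasing sets $B_j\in q$ with $B_j\subset A_j$, and put
\[m_j(\phi)=m(1_{B_j}\phi)/m(B_j),\qquad a_j(\theta)=\overline{t_q(\theta)}\,m_j(\chi_\theta).\]
Each $a_j$ is a function on $\Lambda/\Lambda_0$, square summable by Bessel's inequality. Enumerate the cosets. By taking $B_j$ small enough, we arrange that $|a_j-1|\le4^{-j}$ on the first $j$ cosets and on the finitely many cosets where $|a_i|>4^{-j}$ for some $i<j$. Then $a_j\to1$ pointwise and
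\begin{equation}\label{eq:lac}
|a_i|\,|a_j-1|\le2\cdot4^{-j}\qquad(i<j).
\end{equation}

Now take any measure preserving system and work in the range of $P_\Lambda$. Let $T_j$ be the weak $m_j$-average of the operators $S^n$, and put $U_j=T_j(S^q)^{-1}$. Then $U_j$ is a positivity preserving contraction with multiplier $a_j$.

{\bf Claim}: $\|\sup_jU_j|e|\|_2\le3\|e\|_2$.

{\bf Proof of the Claim}: Let $h_1,\dots,h_J\ge0$ have disjoint supports, and suppose that $h=\sum h_j$ has norm $1$. By duality it suffices to show that $v=\sum U_j^*h_j$ has norm at most $3$. By \eqref{eq:lac}, $\|U_jU_i^*-U_i^*\|\le2\cdot4^{-j}$ for $i<j$. Hence
\[\|v\|^2\le1+2\sum_{i<j}\big(\langle U_i^*h_i,h_j\rangle+2\cdot4^{-j}\big)\le3+2\langle v,h\rangle\le3+2\|v\|.\]
This proves the Claim.

Finite sums of bounded eigenfunctions are dense, and for them $U_je\to e$ a.e. By the Claim the same holds for all $e$, so $T_je\to S^qe$ a.e.

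Next, $m_j$ represents $T_j$ on $\Lambda$. The identity $m_j(e'_w)=T_je'(w)$ is clear for finite sums $e'$ of bounded eigenfunctions. It extends by approximation, since
\[|m_j((e-e')_w)|\le m(B_j)^{-1}P_{\Lambda_0}|e-e'|(w)\quad\text{a.e.}\]
Thus any cluster point $m'$ of $(m_j)$ represents $S^q$. As $S^q|e|^2=|S^qe|^2$, we get $m'(|e_w-S^qe(w)|^2)=0$ a.e. Any $q'\in\supp m'$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
Let $\Lambda=\Lambda(\B)$. The spaces $\chi_\theta L^2(\B)$ attached to distinct cosets of $\Lambda$ are orthogonal, so each function is orthogonal to all but countably many of them. Enlarge $\mathcal C\cup\mathcal S\cup\{1\}$ to a countable set $\mathcal C'$, closed under products and conjugation, with the following property: if a member of $\mathcal C'$ is not orthogonal to $\chi_\theta L^2(\B)$, then $\mathcal C'$ contains a character from the coset $\theta\Lambda$.

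Let $\B'$ be generated by $\B$ and $\mathcal C'$. The products $\phi b$ with $\phi\in\mathcal C'$ and $b\in L^\infty(\B)$ span a dense subspace of $L^2(\B')$. It follows that $\B'$ is saturated and that $\Lambda$ has countable index in $\Lambda'=\Lambda(\B')$.

Put $Z=Z(\R\cup\mathcal S)$. It suffices to find $q^*\in Z$ representing the identity on $\Lambda'$, for then $\R'=\R(\B',q^*)$ works.

Take $q\in Z(\mathcal S)\cap\supp m_p$. Apply Lemma \ref{lem:diff} to $m_p$, $q$ and the sets $\{n:|\phi(n)-\phi(0)|<1/i\}$, where $\phi\in\mathcal S$ and $i\in\N$. We obtain $q_1\in Z$ representing $S^q$ on $\Lambda'$.

The character $t_q$ may be nontrivial on $\Lambda'$, and we remove it using the semigroup structure. By Lemma \ref{lem:semi}, the ultrafilters $q_{j+1}=q_j+q_1$ lie in $Z$. For a $\Lambda'$-function $e$ and a.e.\ $w$,
\[\ulim{q_{j+1}}e_w=\ulim{q_j}_k\ \ulim{q_1}_ne(S^nS^kw)=\ulim{q_j}(S^qe)_w.\]
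So $q_j$ represents $(S^q)^j$. Let $m$ be a cluster point of the means $\frac1J\sum_{j\le J}q_j$. Then $\supp m\subset Z$. By the pointwise ergodic theorem for the Markov operator $S^q$, the mean $m$ represents $P_{\Lambda_0}$ on $\Lambda'$, where
\[\Lambda_0=\{\theta\in\Lambda':t_q(\theta)=1\}\supset\Lambda.\]

Consider the continuous map $q''\mapsto t_{q''}|_{\Lambda'}$ from $\beta\Z$ to the compact dual of $\Lambda'$. The image of $m$ has Fourier transform $1_{\Lambda_0}$, so it is the Haar measure of a closed subgroup. Hence some $q''\in\supp m$ has $t_{q''}=1$ on $\Lambda'$. A second application of Lemma \ref{lem:diff}, to $m$ and $q''$, gives $q^*$.
\end{proof}

\section{Construction of the ultrafilter}
Theorem \ref{thm:main} will follow by iterating the next lemma.

\begin{lem}\label{lem:step}
Let $(\B,\R)$ be good, with $\B$ generated by fewer than $\cc$ functions. Let $X,f,g,\mu$ be as in Section 4 and let $\mu(B)>0$. Then there are $x\in B$ and a good pair $(\B',\R')\ge(\B,\R)$, with $\B'$ countably generated over $\B$, such that \eqref{eq:rec} holds for every $p\in Z(\R')$.
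\end{lem}
\begin{proof}
By Proposition \ref{prop:ext} with $\mathcal S=\emptyset$, we may assume that $L^2(Y)\subset L^2(\B)$. In particular $\Gamma\subset\Lambda(\B)$. By Lemma \ref{lem:semi} there is an idempotent $p\in Z(\R)$.

{\bf Claim}: For all $F,G$, the function $\varphi(x)=\tilde p(\Phi^\sharp(x))$ is $\mu$-measurable, and $\int H\varphi\,d\mu=\ulim p c_H$ for all bounded $H$.

{\bf Proof of the Claim}: Take $e$ and $N$ from Proposition \ref{prop:tame}. By Lemma \ref{lem:orth}(3) and condition (3) for good pairs,
\[|\varphi(x)-\tilde p(N(x))|\le P^fe(x)+P^ge(x)\quad\text{a.e.}\]
The function $\tilde p(N(x))$ is measurable, and the right side has integral less than $2\varepsilon$. Taking $\varepsilon=2^{-j}$ shows that $\varphi$ is an a.e.\ limit of measurable functions.

Let $|H|\le1$. Integrating the inequality of Proposition \ref{prop:tame} and using Lemma \ref{lem:orth}(1) on both sides, we get $|c_H-\int HN\,d\mu|\le2\varepsilon$ in $L^\infty(\dd)$. The functional $\tilde p$ commutes with Bochner integrals in $C(Y)$. Hence $|\int H\varphi\,d\mu-\ulim p c_H|\le4\varepsilon$, and the Claim follows.

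Let $\mathcal U$ be a countable base of $X$. For $U\in\mathcal U$ write $\Phi_U,r_U,\varphi_U$ for the objects attached to $F=G=1_U$. Then $\varphi_U\ge0$. For $U'=\{x\in U:\varphi_U(x)=0\}$ the Claim gives
\[\ulim p\mu(U'\cap f^{-n}U\cap g^{-n}U)=0.\]
All members of $p$ are IP sets, so Theorem \ref{thm:FK} forces $\mu(U')=0$. After removing a null set from $B$, we have $\varphi_U(x)>0$ whenever $x\in B\cap U$.

We now find $x\in B$ such that
\begin{equation}\label{eq:perp}
r_U(x)\perp L^2(\B)\quad\text{for all }U\in\mathcal U.
\end{equation}
If $B$ contains an atom $x$, then $r_U(x)=0$ by Lemma \ref{lem:orth}(2). Otherwise that lemma and Theorem \ref{thm:My} give $P\subset B$ of cardinality $\cc$ such that, for each $U$, the vectors $r_U(x)$, $x\in P$, are pairwise orthogonal. A given vector is orthogonal to all but countably many of them. Since $L^2(\B)$ has a dense subset of cardinality less than $\cc$, some $x\in P$ satisfies \eqref{eq:perp}.

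For this $x$ and each $U\in\mathcal U$ containing it, $\E(\Phi_U(x)|\B)=\Phi_U^\sharp(x)$, and therefore
\[m_p(R(x,U))=\varphi_U(x)>0.\]
These sets form a filter base, so some $q\in\supp m_p$ contains them all. Let $\mathcal S$ consist of all shifts of the sequences $u(f^nx)$ and $u(g^nx)$, where $u$ runs over a countable dense subset of $C(X)$. Then $q\in Z(\mathcal S)$, and Proposition \ref{prop:ext} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Up to isomorphism there are $\cc$ tuples $(X,f,g,\mu,B)$ as in Lemma \ref{lem:step} with $B$ Borel. List them in order type $\cc$.

The trivial $\sigma$-algebra and the constant sequences form a good pair. Starting from it, use Lemma \ref{lem:step} at successor stages and Proposition \ref{prop:limit} at limit stages to build an increasing chain $(\B_\alpha,\R_\alpha)_{\alpha<\cc}$, treating the $\alpha$th tuple at stage $\alpha+1$. This is possible because $\B_\alpha$ is generated by at most $|\alpha|+\aleph_0<\cc$ functions.

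The set $\bigcap_\alpha Z(\R_\alpha)$ is a nonempty closed subsemigroup of $\supp\dd$, so it contains an idempotent $p$. Each member of $p$ has positive $\dd$-measure, hence positive upper density. By construction $p$ satisfies the last assertion of the theorem. Commuting homeomorphisms always have an invariant measure, so the first assertion holds for them.

Finally let $f,g$ be commuting continuous maps. The space
\[\{(x_{i,j})\in X^{\Z^2}:x_{i+1,j}=fx_{i,j},\ x_{i,j+1}=gx_{i,j}\}\]
is nonempty by compactness, and its two shifts are commuting homeomorphisms. The coordinate $x_{0,0}$ of a point satisfying \eqref{eq:rec} for these shifts satisfies it for $f,g$.
\end{proof}

\begin{rem}
Sections 3 and 4 use the fact that there are only two maps. We do not know whether Theorem \ref{thm:main} holds in ZFC for three commuting maps.
\end{rem}

\section{A counterexample on the Cantor cube}
We show that the product structure in Corollary \ref{cor:prod} is essential.

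\begin{proof}[Proof of Theorem \ref{thm:cube}]
Let $K$ be the group of $2$-adic integers, let $v$ be the $2$-adic valuation, and let $\sigma(n)\in\{0,1\}$ be the parity of $v(n)$. Consider the space of pairs $(x,c)$ with $x\in K$ and $c:K\times\{0,1,2,\dots\}\to\{0,1\}$. It is homeomorphic to $\{0,1\}^{\cc}$. Define a continuous map by $T(x,c)=(x+1,c')$, where
\[c'(z,k)=\begin{cases}\sigma(k+1)&\text{if }x-z\in2^{k+1}K,\\ c(z,k+1)&\text{otherwise.}\end{cases}\]

Write $T^i(x,c)=(x+i,c_i)$ and fix $n\in\N$. We show by induction that $c_i(x,n-i)=\sigma(n)$ for $1\le i\le n$. For $i=1$ this is the definition. For $1\le i<n$, the value $c_{i+1}(x,n-i-1)$ equals $c_i(x,n-i)$ unless $2^{n-i}$ divides $i$, in which case it equals $\sigma(n-i)$. In the latter case $v(i)\ge n-i>v(n-i)$, so $\sigma(n-i)=\sigma(n)$.

Thus $c_n(x,0)=\sigma(n)\ne\sigma(2n)=c_{2n}(x,0)$ for every $n$. So $T^n(x,c)$ and $T^{2n}(x,c)$ never both lie in the neighborhood of $(x,c)$ determined by the coordinate $c(x,0)$.
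\end{proof}

\end{document}
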